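\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}

\title{Le Roux's Conjecture on Degenerate Fixed Points of Index One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Le Roux conjectured that an isolated degenerate fixed point of index one of an area-preserving surface diffeomorphism is accumulated by periodic orbits. We prove this for diffeomorphisms of class $C^{1,1}$, in particular of class $C^2$, and we give counterexamples of class $C^{1,\alpha}$ for every $\alpha<1$. In class $C^\infty$ we also show that such a point is surrounded by arbitrarily small invariant circles.
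\end{abstract}

\section{Introduction}

This paper concerns the dynamics of an area-preserving map near a degenerate fixed point. We first fix the terminology. Let $f$ be a surface diffeomorphism, or a germ of one, preserving the orientation and a smooth area form. A fixed point $p$ is \emph{degenerate} if $1$ is an eigenvalue of $Df(p)$, which means that $Df(p)$ is unipotent. If $p$ is isolated among fixed points, its Lefschetz index is denoted by $\ind(f,p)$. We say that $p$ is \emph{accumulated by periodic orbits} if each neighborhood of $p$ contains an entire periodic orbit other than $\{p\}$. The following problem is recorded in~\cite{Yan}.

\begin{Conjecture}[Le Roux]\label{conj}
An isolated degenerate fixed point of index one of an area- and orientation-preserving surface diffeomorphism is accumulated by periodic orbits.
\end{Conjecture}

All iterates of $f$ have index one at such a point~\cite{SS}. By the index theorem of Le Calvez and Yoccoz~\cite{LeCY}, every neighborhood of $p$ therefore contains a full orbit other than $\{p\}$. The conjecture asks for a periodic one. Yan~\cite{Yan} proved that if the surface has finite area and $f$ is isotopic to the identity relative to $p$, then the Dirac mass at $p$ is a limit of invariant measures carried by periodic orbits. These orbits spend most of their time near $p$, but they may make long excursions. In symplectic topology the points in question are known as symplectically degenerate extrema. They are central to the proofs of the Conley conjecture by Hingston~\cite{Hingston} and Ginzburg~\cite{Ginzburg}, which control the actions of the periodic orbits they produce but not their location; see~\cite{Mazz}. For analytic maps $p$ is stable, by work of Sim\'o~\cite{Simo}; see also~\cite{AE,Ortega}. As far as we know, the conjecture was open even in class $C^\infty$, where $f-{\rm id}$ may be flat at $p$.

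Our two main theorems settle Conjecture~\ref{conj}. The answer depends on the regularity of $f$. Recall that $C^{1,1}$ means that the derivative is locally Lipschitz.

\begin{Theorem}\label{thm_yes}
Let $p$ be an isolated degenerate fixed point of index one of an area- and orientation-preserving germ $f$ of class $C^{1,1}$. For every neighborhood $U$ of $p$ there is $q_0$ such that, for every $q\geq q_0$, the set $U$ contains a periodic orbit of minimal period $q$.
\end{Theorem}

\begin{Theorem}\label{thm_no}
For every $\alpha\in(0,1)$ there is a compactly supported area-preserving diffeomorphism $f$ of $\R^2$, of class $C^{1,\alpha}$ and smooth away from $0$, such that $f(0)=0$, $Df(0)={\rm id}$, some neighborhood of $0$ contains no periodic orbit other than $\{0\}$, and $\ind(f,0)=1$.
\end{Theorem}

For smooth maps we get a conclusion of KAM type, with no assumption on the jets of $f$.

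\begin{Theorem}\label{thm_kam}
If the germ in Theorem~\ref{thm_yes} is of class $C^\infty$, then every neighborhood of $p$ contains an invariant closed disk having $p$ in its interior. In particular, $p$ is Lyapunov stable.
\end{Theorem}

A stable isolated fixed point of an orientation-preserving planar homeomorphism has index one~\cite{DO}. Hence \emph{an isolated degenerate fixed point of a smooth area- and orientation-preserving germ is stable if and only if its index is one}. This extends the stability criterion of~\cite{Simo,Ortega} from analytic to smooth maps.

Our starting point is the method of Hryniewicz and Le Calvez~\cite{HLC}. To study an invariant circle, they modify a generating function so that the germ becomes a map of a half-cylinder, and they collapse the boundary to a fixed point of index one, to which a theorem on planar maps applies. For Theorem~\ref{thm_yes} we also extend the germ through a generating function, but then we open the fixed point into a circle and use the following classical result; see~\cite{BN}.

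\begin{Theorem}[Poincar\'e and Birkhoff]\label{thm_PB}
Consider an area-preserving homeomorphism of $\R/\Z\times[0,1]$ isotopic to the identity. If a lift to $\R\times[0,1]$ moves one boundary line strictly to the left and the other strictly to the right, then this lift has a fixed point.
\end{Theorem}

The difficulty is to show that the resulting periodic orbits belong to the germ and not to the extension. This is done in Lemma~\ref{lemma_flux}, which bounds the drift of the generating function during one turn around $p$. The example of Theorem~\ref{thm_no} is built on a half-cylinder whose end is collapsed as in~\cite{HLC}, except that we collapse it along a tight spiral in order to gain regularity.

\begin{Remark}
Theorems~\ref{thm_yes} and~\ref{thm_kam} are local, so they apply to Poincar\'e maps of Reeb flows on arbitrary $3$-manifolds. If the Poincar\'e map of a periodic orbit has an isolated degenerate fixed point of index one, then the orbit lies inside arbitrarily thin invariant solid tori, each containing infinitely many periodic orbits.
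\end{Remark}

Our arguments are two-dimensional and leave the following question open; compare~\cite{Hingston,Mazz}.

\begin{Question}
In dimension at least four, is a symplectically degenerate maximum of a smooth symplectic germ accumulated by periodic orbits?
\end{Question}

\section{Proof of Theorem~\ref{thm_yes}}\label{sec_yes}

Take a Darboux chart with $p=0\in\R^2$, and let $J$ be the counterclockwise quarter turn. We will use Glaeser's inequality: if $S\geq0$ and $|D^2S|\leq\epsilon$ on $\R^2$, then
\begin{equation}\label{glaeser}
|\nabla S|^2\leq2\epsilon S.
\end{equation}
To see it, evaluate $S$ at $z-\nabla S(z)/\epsilon$. The same argument works near $0$ for a non-negative germ with $S(0)=0$.

\begin{Lemma}\label{lemma_ext}
After a linear symplectic change of coordinates, and after possibly replacing $f$ by $f^{-1}$, there is a $C^2$ function $S\colon\R^2\to[0,\infty)$ with the following properties.
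\begin{itemize}\itemsep=0pt
\item[\rm(S1)] $S(0)=0$, the origin is the only critical point of $S$, and $\det D^2S(0)=0$.
\item[\rm(S2)] $|D^2S|\leq1/10$, and $D^2S$ is Lipschitz with some constant $M$.
\item[\rm(S3)] Outside a compact set, $S(z)=\eta|z|^2+{\rm const}$ with $\eta>0$.
\item[\rm(S4)] With $X=J\nabla S$, the formula
\begin{equation}\label{midpoint}
F\bigl(\zeta-\tfrac12X(\zeta)\bigr)=\zeta+\tfrac12X(\zeta)
\end{equation}
defines an area-preserving diffeomorphism $F$ of $\R^2$ that agrees with $f$ near $0$.
\end{itemize}
If $f$ is smooth, then so is $S$.
\end{Lemma}

\begin{proof}
Since $Df(0)$ is unipotent, a linear symplectic conjugation makes it as close to the identity as we wish. Then $z\mapsto\zeta=(z+f(z))/2$ is an orientation-preserving local diffeomorphism of class $C^{1,1}$. Put $X_0(\zeta)=f(z)-z$. Preservation of area reads
\[
\det\bigl({\rm id}+\tfrac12DX_0\bigr)=\det\bigl({\rm id}-\tfrac12DX_0\bigr),
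\]
which is equivalent to $\dv X_0=0$. So $X_0=J\nabla S_0$, where $S_0$ is of class $C^{2,1}$ and $S_0(0)=0$. We may assume that $|D^2S_0|\leq1/30$. The origin is an isolated degenerate critical point of $S_0$, and the index of $\nabla S_0$ there is $\ind(f,0)=1$.

The index of the gradient at an isolated critical point in the plane is $c_0-c_1+c_2$, where the $c_i$ are the ranks of the critical groups. Moreover, $c_0=c_2=0$ unless the point is a local extremum~\cite[Chapter~8]{MW}. Thus $0$ is a local extremum, and it is strict because there are no other critical points. Inverting $f$ changes the sign of $S_0$, so we may assume that it is a minimum.

The small positive levels of $S_0$ near $0$ are Jordan curves around $0$. By a $C^1$-small change supported in an annulus, we make $S_0$ smooth near one of these levels. The region between a smooth Jordan curve and a large circle is a smooth annulus. Hence the germ of $S_0$ extends to a function $S_1\geq0$ of class $C^{2,1}$ on $\R^2$, with no critical point besides $0$, and equal to $|z|^2$ far away.

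Choose $h_1>0$ so small that on $\{S_1\leq h_1\}$ we have $|D^2S_1|\leq1/30$ and, by~\eqref{glaeser}, $|\nabla S_1|^2\leq S_1/15$. Given $\eta\in(0,1)$, take a smooth function $\chi$ such that
\[
\chi(s)=s\ \text{near }0,\qquad 0<\chi'\leq1,\qquad |\chi''(s)|\leq1/s,\qquad \chi'=\eta\ \text{on }[h_1,\infty).
\]
Set $S=\chi\circ S_1$. On $\{S_1\leq h_1\}$ we get $|D^2S|\leq1/30+1/15=1/10$. The same bound holds elsewhere if $\eta$ is small. This gives (S1)--(S3). The maps ${\rm id}\pm X/2$ are diffeomorphisms of $\R^2$ with equal Jacobians, which gives (S4).
\end{proof}

It suffices to prove the theorem for $F$. For $z\neq0$, call the oriented segment from $z$ to $F(z)$ a \emph{step}. A step with midpoint $\zeta\neq0$ is parametrized by $\zeta+sX(\zeta)$, $|s|\leq1/2$, and has length $\delta=|\nabla S(\zeta)|>0$.

\begin{Lemma}\label{lemma_step}
Every point $z'$ of this step satisfies
\begin{equation}\label{along_step}
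|\nabla S(z')-\nabla S(\zeta)|\leq\delta/20,\qquad |S(z')-S(\zeta)|\leq S(\zeta)/400.
\end{equation}
Moreover,
\begin{equation}\label{cubic}
|S(F(z))-S(z)|\leq M\delta^3/24.
\end{equation}
\end{Lemma}

\begin{proof}
The first inequality follows from (S2). The function $g(s)=S(\zeta+sX(\zeta))$ has $g'(0)=0$ and $|g''|\leq\delta^2/10$. Hence $|g(s)-g(0)|\leq\delta^2/80$, and $\delta^2\leq S(\zeta)/5$ by~\eqref{glaeser}. Finally, $g''$ is Lipschitz with constant $M\delta^3$, and
\[
g(\tfrac12)-g(-\tfrac12)=\int_0^{1/2}\!\int_0^s\bigl(g''(u)-g''(-u)\bigr)\,\dd u\,\dd s.
\]
This gives~\eqref{cubic}.
\end{proof}

In particular, steps avoid $0$ and are transverse to the gradient lines of $S$. These lines play the role of a transverse foliation in the sense of Le Calvez~\cite{LeC}, a tool on which~\cite{Yan} also relies. Call a periodic orbit of $F$ \emph{simple} if its steps form a Jordan curve going counterclockwise around $0$.

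\begin{Lemma}\label{lemma_simple}
For every large $q$ there is a simple periodic orbit $O_q$ of minimal period $q$. Moreover, $\min_{O_q}S\to0$ as $q\to\infty$.
\end{Lemma}

\begin{proof}
By (S3), outside a compact set $F$ is a rotation by an angle $2\pi\rho$ with $0<\rho<1/2$. Take a large round disk, remove $0$, and use the coordinates $(\arg z/2\pi,\pi|z|^2)$. Then $F$ extends to an area-preserving homeomorphism of a closed annulus, acting on the inner boundary as $DF(0)$ acts on rays. The steps give a homotopy from the identity to $F$, and hence a lift $\widetilde F$.

This lift translates the outer boundary by $\rho$. It has a fixed point on the inner boundary, because $DF(0)$ fixes a non-zero vector. So $\widetilde F^q$ moves the points of the inner boundary by less than $1$. If $q\rho>1$, Theorem~\ref{thm_PB} applies to $\widetilde F^q-(1,0)$. We get $z\neq0$ with $F^q(z)=z$ whose first $q$ steps form a closed polygon $\Gamma$ with winding number $1$ around $0$.

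The flow of $\nabla S/|\nabla S|^2$ identifies $\R^2\setminus\{0\}$ with the product of a large circle and $(0,\infty)$. So there is a $C^1$ submersion $\vartheta\colon\R^2\setminus\{0\}\to\R/\Z$ which is constant on gradient lines and equals $\arg z/2\pi$ far away. The sign of $\dd\vartheta(v)$ is that of $\langle X,v\rangle$. By~\eqref{along_step}, $\dd\vartheta$ is positive along every step. Since $\int_\Gamma\dd\vartheta=1$, the map $\vartheta$ sends the parametrized polygon $\Gamma$ bijectively to $\R/\Z$. Hence the orbit $O_q$ of $z$ is simple, with minimal period $q$.

The integral of $\dd\vartheta$ over the step starting at a point is a positive continuous function on $\R^2\setminus\{0\}$, and it equals $\rho$ far away. It is at most $1/q$ at some point of $O_q$. Such a point must tend to $0$ as $q\to\infty$.
\end{proof}

To control the rest of $O_q$ we need an inequality in one variable.

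\begin{Lemma}\label{lemma_1d}
Let $g\geq0$ be a $C^2$ function on an interval of length at most $1$. Suppose that $|g''|\leq1$ and that $g''$ is $M$-Lipschitz. Then, for all $h>0$,
\[
\int_{\{g\leq h\}}|g'g''|\leq2(M+1)h.
\]
\end{Lemma}

\begin{proof}
Let $I$ be a component of $\{g''\neq0\}$. Since $g'$ is monotone on $I$, this interval splits into at most two pieces on which $g$ is monotone. Hence $\int_{I\cap\{g\leq h\}}|g'|\leq2h$, and it remains to see that $\sum_I\sup_I|g''|\leq M+1$. If $g''$ has no zero, there is one term and it is at most $1$. Otherwise $g''$ vanishes at an endpoint of each $I$, so that $\sup_I|g''|\leq M|I|$.
\end{proof}

\begin{Lemma}\label{lemma_flux}
Suppose that $\{S\leq3h\}$ lies in a square of side $\ell\leq1$ with sides parallel to the axes. Then every simple periodic orbit $O$ satisfies
\[
\sum_{z\in O,\ S(z)\leq h}|S(F(z))-S(z)|\leq2M(M+1)\,\ell h.
\]
\end{Lemma}

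\begin{proof}
Let $\Omega$ be the disk bounded by the steps of $O$. Consider the $C^1$ vector field
\[
V=\bigl(|S_x|S_x,\ |S_y|S_y\bigr).
\]
On a step with midpoint $\zeta$ and length $\delta$, the outward unit normal of $\Omega$ is $\mathbf n=\nabla S(\zeta)/\delta$. We have
\[
\langle V(\zeta),\mathbf n\rangle=\bigl(|S_x(\zeta)|^3+|S_y(\zeta)|^3\bigr)/\delta\geq\delta^2/\sqrt2.
\]
By~\eqref{along_step}, $|V-V(\zeta)|\leq2\cdot\frac{21}{20}\cdot\frac1{20}\,\delta^2$ on the step. Hence $\langle V,\mathbf n\rangle\geq\delta^2/2$ on the whole step.

Let $\beta\colon[0,\infty)\to[0,1]$ be smooth and non-increasing, equal to $1$ on $[0,2h]$ and to $0$ on $[3h,\infty)$. Since $\beta'\leq0$ and $\langle\nabla S,V\rangle\geq0$,
\[
\dv\bigl(\beta(S)V\bigr)\leq2\beta(S)\bigl(|S_xS_{xx}|+|S_yS_{yy}|\bigr).
\]
If $S(z)\leq h$, then the step starting at $z$ lies in $\{S\leq2h\}$, by~\eqref{along_step}. The flux of $\beta(S)V$ through it is thus at least $|F(z)-z|^3/2$. The flux through every other step is non-negative. The divergence theorem on $\Omega$ gives
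\[
\frac12\sum_{z\in O,\ S(z)\leq h}|F(z)-z|^3\leq2\int_{\{S\leq3h\}}\bigl(|S_xS_{xx}|+|S_yS_{yy}|\bigr)\leq24(M+1)\,\ell h.
\]
The last inequality is Lemma~\ref{lemma_1d}, applied on the horizontal and on the vertical segments of the square. Now use~\eqref{cubic}.
\end{proof}

We can now prove Theorem~\ref{thm_yes}. The sets $\{S\leq3h\}$ shrink to $\{0\}$ as $h\to0$. Fix $h$ so small that $\{S\leq h\}\subset U$ and that Lemma~\ref{lemma_flux} applies with $2M(M+1)\ell\leq1/2$. By Lemma~\ref{lemma_simple}, for every large $q$ there is $z\in O_q$ with $S(z)\leq h/2$. Let $j\leq q$ and suppose that $S(F^i(z))\leq h$ for $0\leq i<j$. Then Lemma~\ref{lemma_flux} gives $S(F^j(z))\leq h/2+h/2$. By induction, $O_q\subset\{S\leq h\}\subset U$. \qed

\section{Proof of Theorem~\ref{thm_no}}

We first build a map with a first integral whose zero set contains an arc ending at the fixed point. This arc cuts the other levels open near the fixed point. It is then possible to make the integral increase along orbits while preserving area.

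In this section $\Phi_Q^s$ is the flow of the vector field $X_Q$ defined by $i_{X_Q}\omega=\dd Q$. Let $k\geq2$ be an integer, to be chosen in terms of $\alpha$, and put $m=3k$. Consider the half-cylinder of points $(I,\varphi)\in(0,\infty)\times\R/10\Z$, with $\omega=\dd I\wedge\dd\varphi$. By its \emph{end} we mean the end $I\to0$. Choose a smooth positive even function $b$ on $\R/10\Z$ with
\begin{equation}\label{tuning}
b(\varphi)=|\varphi|\quad\text{for }1\leq|\varphi|\leq4,\qquad\int_0^1b^{-1/m}=\frac m{m-1},
\end{equation}
and let $H=I^mb(\varphi)$. Along the flow of $H$ we have $\dot\varphi=-mH^{1-1/m}b^{1/m}$. So, near the end, $\Phi_H^s$ decreases $\varphi$ by an amount in $(0,1)$ for all $s\in(0,1]$.

On the universal cover we use the coordinates $(t,E)\in\R\times(0,\infty)$ given by
\[
E=H,\qquad t=-\frac1mE^{1/m-1}\int_0^\varphi b^{-1/m}.
\]
Then $X_H=\partial_t$ and $\omega=\dd t\wedge\dd E$. Put $h(t)=((m-1)|t|)^{-m/(m-1)}$, with $h(0)=\infty$. By~\eqref{tuning},
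\begin{equation}\label{channel}
|t|=\frac{I^{1-m}}{m-1},\qquad h(t)=I^m,\qquad E=|\varphi|\,h(t)\qquad\text{for }1\leq|\varphi|\leq4.
\end{equation}
The sector $\Sigma=\{|\varphi|<4\}=\{E<4h(t)\}$ projects injectively to the cylinder, and we identify it with its image.

For $j\in\Z$ let $C_j=[j-\frac12,j+\frac12]\times(0,\infty)$. We identify each strip $C_j$ with $C_0$ by translation in $t$. Fix a smooth function $B(t,e)$, compactly supported in $(-\frac12,\frac12)\times(1,3)$, with $B(0,e)=0$ for all $e$ and $\partial_tB(0,e)=1$ for $e\in[\frac32,2]$. Write $h_n=h(n)$. For $n\geq n_0$ define on $C_0$
\[
P_n(t,E)=2(h_n-h_{n+1})\,B(t,E/h_n),
\]
and put $P_n=0$ for $0\leq n<n_0$. Let $P$ be equal to $P_n$ on $C_n$ and to $-P_n$ on $C_{-n}$. Since $h_{n+1}/h_n\to1$, we can choose $n_0\geq1$ so that $h_{n+1}\geq\frac34h_n$ for $n\geq n_0$ and so that $P$ is supported in $\{1<|\varphi|<4\}$. We also regard $P$ as a smooth function on the cylinder, supported in $\Sigma$, and define
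\[
f_0=\Phi_H^1\circ\Phi_P^1.
\]

\begin{Lemma}\label{lemma_integral}
Near the end there are a continuous function $L$ with $0\leq L\leq3H$, and a smooth symplectic map $\Theta$ from the open set $\{L>0\}$ to the cylinder, such that the following holds near the end.
\begin{itemize}\itemsep=0pt
\item[\rm(a)] $L\circ f_0=L$, and $L=H\circ\Theta$ on $\{L>0\}$.
\item[\rm(b)] $\Theta$ takes no value on the ray $\{\varphi=0\}$.
\item[\rm(c)] The set $\{L=0\}$ contains no periodic orbit of $f_0$.
\item[\rm(d)] The maps $\Phi_H^1\circ\Phi_P^s$, $s\in[0,1]$, have no fixed points.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $g_n\colon C_0\to C_0$ be the time-one map of $P_n$, for $n\geq1$. It is supported in $\{h_n<E<3h_n\}$. So every $g_N$ with $N\geq n$ fixes $\{E\geq3h_n\}$ pointwise and preserves its complement. It follows that the limit
\[
L_n=\lim_{N\to\infty}E\circ g_N\circ\dots\circ g_n
\]
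is uniform, and that $L_n$ is continuous. If a point is first moved by $g_N$, then $E>h_N$ and $L_n\leq3h_N$ at that point. Hence $L_n\leq3E$. On $\{L_n>0\}$ the sequence $g_N\circ\dots\circ g_n$ is locally eventually constant. Its limit $\Lambda_n$ is therefore a smooth symplectic map, with $L_n=E\circ\Lambda_n$.

Define $(L,\Theta)$ to be $(L_n,\Lambda_n)$ on both $C_n$ and $C_{1-n}$, for every $n\geq1$, so that $\Theta$ sends each strip to itself. Near the edges of the strips, $L=E$ and $\Theta={\rm id}$. With $n'=\max(n,n_0)$, the same is true on the part $\{E\geq3h_{n'}\}$ of $C_n$ and $C_{1-n}$. The part $\{E\leq3h_{n'}\}$ lies in $\Sigma$, because $3h_{n'}\leq4h_{n'+1}<4h(n'+\frac12)$. So we can transfer $L$ and $\Theta$ from $\Sigma$ to the cylinder, extending them by $H$ and by the identity.

In the coordinates $(t,E)$, the map $\Phi_H^1\circ\Phi_P^1$ sends $C_n$ to $C_{n+1}$ by $g_n$, sends $C_0$ to $C_1$ by the identity, and sends $C_{-n}$ to $C_{1-n}$ by $g_n^{-1}$. Since $L_n=L_{n+1}\circ g_n$, it preserves $L$. Now lift a point near the end to $\{|\varphi|\leq5\}$. Its image lies in $\{|\varphi|<6\}$, so it projects into $\Sigma$ only if it lies in $\Sigma$. Therefore $L\circ f_0=L$ on the cylinder too. This proves (a).

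Since $B(0,\cdot)=0$, each $g_n$ preserves the line $\{t=0\}$, and it preserves the order on this line. For $n\geq n_0$, the choice of $P_n$ gives $g_n(0,2h_n)=(0,2h_{n+1})$. Hence $L=0$ on the segment $\{t=0,\ E\leq2h_{n_0}\}$. Only points of the ray $\{\varphi=0\}=\{t=0\}$ can be sent to this ray by $\Theta$. This proves (b).

The map $\Phi_P^s$ preserves $\Sigma$ and changes $t$ by less than $1$. So if a point near the end and its image under $\Phi_H^1\circ\Phi_P^s$ both lie in $\Sigma$, then $t$ has strictly increased. Since $\{L=0\}\subset\Sigma$, we get (c). Outside $\Sigma$ the map is $\Phi_H^1$, and (d) follows as well.
\end{proof}

Next we collapse the end. On $\R^2\setminus\{0\}$ use the coordinates $(A,\theta)\in(0,\infty)\times\R/10\Z$ defined by $z=\sqrt{10A/\pi}\,{\rm e}^{2\pi{\rm i}\theta/10}$. The standard area form is $\dd A\wedge\dd\theta$. Let $w(A)=A^k$, let $\tau$ be a primitive of $1/w$, and let $G$ be a smooth function on $\R/10\Z$ with $G''=1$ on $[-4,4]$. Consider the relations
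\begin{equation}\label{spiral}
\theta=\varphi+\tau(A)+w'(A)G(\varphi),\qquad I=A+w(A)G'(\varphi).
\end{equation}
For small $A$, the maps $(A,\varphi)\mapsto(A,\theta)$ and $(A,\varphi)\mapsto(I,\varphi)$ are diffeomorphisms onto neighborhoods of the ends, and
\[
\dd A\wedge\dd\theta=(1+w'G')\,\dd A\wedge\dd\varphi=\dd I\wedge\dd\varphi.
\]
Thus~\eqref{spiral} identifies a neighborhood of the end symplectically with a punctured neighborhood of $0\in\R^2$, and $I/A\to1$. From now on $H$, $P$ and $L$ are viewed as functions near $0\in\R^2$ that vanish at $0$.

\begin{Lemma}\label{lemma_holder}
If $k$ is large enough, then $H$ and $P$ are of class $C^{2,\alpha}$ near $0$, and their $2$-jets vanish at $0$.
\end{Lemma}

\begin{proof}
Write $u\lesssim v$ if $|u|\leq CA^{-c}v$ for small $A$, where $C$ may depend on $k$ but $c$ does not. Let $D^j$ stand for derivatives of order $j\in\{1,2,3\}$ in Cartesian coordinates. We have $D^jA\lesssim1$, $D^j\theta\lesssim1$, $D^jw\lesssim w$ and $D^j\tau\lesssim w^{-1}$.

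By~\eqref{spiral}, $\varphi$ is a function of $(A,\theta-\tau(A))$ that is smooth up to $A=0$ and has bounded derivatives. Hence
\[
D^j\varphi\lesssim w^{-j},\qquad D^jI\lesssim w^{1-j}.
\]
The function $I^m$ and its first three derivatives in $I$ are $\lesssim w^3$. It follows that $D^jH\lesssim w^{3-j}$.

Where $G''=1$, differentiating~\eqref{spiral} gives
\[
\dd I-w\,\dd\theta=(w'G'-ww''G)\,\dd A-ww'G'\,\dd\varphi.
\]
So on the support of $P$ we have the better estimate $DI\lesssim w$. This is the gain provided by the spiral. By~\eqref{channel}, on this support $t$ is locally a function of $I$ alone, whose first three derivatives are $\lesssim w^{-3}$. The chain rule gives
\[
Dt\lesssim w^{-2},\qquad D^2t\lesssim w^{-4},\qquad D^3t\lesssim w^{-5}.
\]
On the part of the support that lies in $C_{\pm n}$, the number $h_n$ is comparable to $I^m$, and $h_n-h_{n+1}$ is comparable to $|h'(t)|=mI^{2m-1}$. Hence $D^j(H/h_n)\lesssim w^{-j}$ and $h_n-h_{n+1}\lesssim w^6$. We conclude that $D^jP\lesssim w^{6-2j}\leq w^{3-j}$.

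Therefore there is a constant $c$, independent of $k$, such that both $Q=H$ and $Q=P$ satisfy
\[
|D^jQ(z)|\leq C|z|^{2k(3-j)-c},\qquad 0\leq j\leq3.
\]
Choose $k$ with $2k(1-\alpha)\geq c+1$. Then $Q$ is $C^2$ with vanishing $2$-jet at $0$, and $|D^2Q(z)|\leq C|z|$. Let $|z'|\leq|z|$. If $|z-z'|\geq|z|/2$, then $|D^2Q(z)-D^2Q(z')|\leq C|z-z'|$. Otherwise
\[
|D^2Q(z)-D^2Q(z')|\leq C|z|^{-c}\min\bigl(|z|^{2k},|z-z'|\bigr)\leq C|z|^{2k(1-\alpha)-c}|z-z'|^\alpha.\qedhere
\]
\end{proof}

Thus $f_0$ is an area-preserving germ of class $C^{1,\alpha}$, smooth away from $0$ and tangent to the identity at $0$. It remains to destroy its periodic orbits.

By Lemma~\ref{lemma_integral}(b), $\varphi\circ\Theta$ is a smooth function on $\{L>0\}$ with values in the interval $(0,10)$. Choose smooth functions $c_i\geq0$, compactly supported in $(0,\infty)$, such that the sets $\{c_i>0\}$ cover $(0,\infty)$. Since $L$ is continuous, the function
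\[
K_i=c_i(L)\,(\varphi\circ\Theta)=\bigl(c_i(H)\,\varphi\bigr)\circ\Theta
\]
extends by zero to a smooth function on a fixed closed disk around $0$, and it vanishes near $\{L=0\}$. Choose $a_i>0$ with $a_i\|K_i\|_{C^i}\leq2^{-i}$. Then $K=\sum a_iK_i$ is smooth, and it is flat on $\{L=0\}$. Since $\Theta$ is symplectic, on $\{L>0\}$ we have
\[
\dd L(X_K)=\sum_ia_i\,c_i(L)\,(\partial_IH)\circ\Theta>0.
\]

Put $f_s=\Phi_K^s\circ f_0$ for $s\in(0,1]$. These maps are defined on a common neighborhood of $0$. There we have $L\circ f_s>L$ on $\{L>0\}$, while $f_s=f_0$ on $\{L=0\}$. By Lemma~\ref{lemma_integral}(c), this neighborhood contains no periodic orbit of $f_s$ other than $\{0\}$.

The families $f_s$, $\Phi_H^1\circ\Phi_P^s$ and $\Phi_H^s$ join $f_1$ to $\Phi_H^\epsilon$, for any small $\epsilon>0$, through maps without fixed points in a common punctured disk. Hence $\ind(f_1,0)$ is the index of the vector field $X_H$ at $0$. This index is $1$, because the orbits of $X_H$ are Jordan curves around $0$.

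Finally, as in Lemma~\ref{lemma_ext}, the germ $f_1$ has a generating function of class $C^{2,\alpha}$, smooth away from $0$ and with vanishing $2$-jet at $0$. Multiply it by $\beta(z/r)$, where $\beta$ is a bump function equal to $1$ near $0$. For small $r$ the product is $C^2$-small, and formula~\eqref{midpoint} defines the required diffeomorphism of $\R^2$. \qed

\section{Proof of Theorem~\ref{thm_kam}}

Let $S$, $X$ and $F$ be given by Lemma~\ref{lemma_ext}; they are now smooth. In this section $\Phi_H^s$ is the flow of $X_H=J\nabla H$. As in~\cite{Simo}, we approximate $F$ by a flow and apply Moser's twist theorem. Since $S$ may be flat, we measure all errors against the energy rather than against the distance to $0$, and we must select the energy levels with care.

\begin{Lemma}\label{lemma_scale}
Let $Q$ be a smooth germ with an isolated degenerate critical point at $0$. For $z\neq0$ close to $0$, put $\epsilon=|\nabla Q(z)|^{1/4}$. There are orthonormal coordinates $(x,y)$ centered at $z$ such that, in the coordinates $(x/\epsilon^2,y/\epsilon^3)$, we have $J\nabla Q=\epsilon Y$, where each $C^r$ norm of $Y$ on the unit disk is bounded independently of $z$.
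\end{Lemma}

\begin{proof}
Let $M_Q>0$ be a Lipschitz constant for $D^2Q$. Suppose that both eigenvalues of $D^2Q(z)$ have modulus at least $\sigma=2\sqrt{M_Q}\,\epsilon^2$. On the disk of radius $2\epsilon^4/\sigma$ around $z$ we have $|D^2Q-D^2Q(z)|\leq\sigma/2$. So $z'\mapsto z'-D^2Q(z)^{-1}\nabla Q(z')$ is a contraction of this disk, and its fixed point is a non-degenerate critical point of $Q$. There is no such point near $0$.

We can therefore choose positively oriented orthonormal coordinates with $Q_{xy}(z)=0$ and $|Q_{xx}(z)|\leq\sigma$. Then $Y=(-\epsilon^{-3}Q_y,\epsilon^{-4}Q_x)$. Its value and its first derivatives at the center are bounded. Its higher derivatives are bounded on the unit disk, because each differentiation produces a factor of at most $\epsilon^2$.
\end{proof}

Formula~\eqref{midpoint} says that $F$ is one step of the implicit midpoint rule for $X$. We use the following result of backward error analysis~\cite{BG},~\cite[Chapter~IX]{HLW}. For each $N$ there is a universal expression $\mathcal M_N(Y)=Y+Y_3+\dots+Y_N$, where $Y_j$ is a linear combination of the elementary differentials of order $j$ of the vector field $Y$, with these properties:
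\begin{itemize}\itemsep=0pt
\item $\mathcal M_N$ commutes with affine changes of coordinates and preserves Hamiltonian fields.
\item The midpoint map of $\epsilon Y$ and the time-one map of $\mathcal M_N(\epsilon Y)$ differ at the center of the unit disk by $O(\epsilon^{N+1})$, uniformly for $Y$ in a $C^\infty$-bounded set.
\end{itemize}
An elementary differential of order $j$ either equals $(DY)^{j-1}Y$ or contains at least two undifferentiated factors $Y$.

\begin{Lemma}\label{lemma_nf}
For every integer $\nu\geq1$ there is a smooth germ $H$ with $H(0)=0$, for which $0$ is an isolated degenerate critical point and a strict minimum, such that near $0$
\[
|D^j(F-\Phi_H^1)|\leq CH^{\nu-j},\qquad 0\leq j\leq\nu.
\]
\end{Lemma}

\begin{proof}
Define $H$ by $H(0)=0$ and $X_H=\mathcal M_{8\nu}(X)$. Since $(DX)^2=-\det(DX)\,{\rm id}$ vanishes at $0$, the description of the elementary differentials gives $\nabla H=\nabla S+o(|\nabla S|)$. So $0$ is an isolated critical point of $H$, and $D^2H(0)=D^2S(0)$. Integrating along the gradient lines of $S$, we get $H/S\to1$ at $0$.

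Apply the error estimate in the coordinates of Lemma~\ref{lemma_scale}, with $Q=S$. Together with~\eqref{glaeser}, it gives
\[
|F-\Phi_H^1|\leq C|\nabla S|^{2\nu}\leq CH^\nu.
\]
If $H(z)=E$ is small, the disk of radius $E$ around $z$ lies in $\{H\leq2E\}$. On this disk, the interpolation inequality $|D^jg|\leq C(E^{-j}\|g\|_{C^0}+E^{\nu-j}\|g\|_{C^\nu})$ for $g=F-\Phi_H^1$ gives the remaining bounds.
\end{proof}

For small $e>0$, the level $\{H=e\}$ is a closed orbit of $X_H$. Let $T(e)$ be its period, and let $\mu(e)$ be the minimum of $|\nabla H|$ on it. The integral of $T$ over an interval is the area of the corresponding annulus, which we may assume to be at most $1$.

\begin{Lemma}\label{lemma_twist}
We have $T(e)\to\infty$ as $e\to0$. There are arbitrarily small $E>0$ with $\mu(E)\geq E^5$ and $|T'(E)|\geq1$.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lemma_scale} to $H$ at a point of $\{H=e\}$ where $|\nabla H|=\mu(e)=\epsilon^4$. In the rescaled coordinates, the orbit of this point stays in the unit disk for a time $c/\epsilon$, and its velocity satisfies $|\dot v|\leq C\epsilon|v|$. If $c$ is small, then $|v-v(0)|<|v(0)|$ during this time, so the orbit does not close up. Hence
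\begin{equation}\label{period}
T(e)\geq c\,\mu(e)^{-1/4},
\end{equation}
which proves the first claim.

Suppose that the second claim fails, and take $\rho>0$ small. By the area bound there is $e_0\in[\rho,2\rho]$ with $T(e_0)\leq1/\rho$. If $e\leq e_0$ and $T(e)\leq2/\rho$, then~\eqref{period} gives $\mu(e)\geq(c\rho/2)^4\geq e^5$, and so $|T'(e)|<1$. By continuity, $T\leq1/\rho+2\rho<2/\rho$ on all of $(0,e_0]$. This contradicts the first claim.
\end{proof}

From now on, $E\to0$ along the levels given by Lemma~\ref{lemma_twist}. Call a family of functions \emph{tame} if its derivatives of each order $j\geq0$ are $O(E^{-b_j})$, with exponents $b_j$ that do not depend on $H$, and in particular not on $\nu$. The implied constants may depend on $H$.

\begin{Lemma}\label{lemma_tame}
The annulus $\{|H-E|\leq E^{11}\}$ has coordinates $(\theta,e)$, with $\theta\in\R/\Z$ and $e=H$, in which $\Phi_H^1(\theta,e)=(\theta+1/T(e),e)$. The coordinate change, its inverse and the function $1/T$ are tame. Moreover, $T(E)\leq E^{-11}$.
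\end{Lemma}

\begin{proof}
Let $Z=\nabla H/|\nabla H|^2$, and follow $Z$ from the level $E$ for a time of at most $E^{11}$ in either direction. As long as $|\nabla H|\geq E^5/2$, we move by at most $2E^6$, which changes $\nabla H$ by $O(E^6)$. So $|\nabla H|\geq E^5/2$ on the whole annulus. Hence $Z$ is tame there, and $\dv Z=O(E^{-10})$.

Let $\gamma$ be an orbit of $Z$ with $H(\gamma(e))=e$, and put $\Psi(t,e)=\Phi_H^t(\gamma(e))$. Then $|\det D\Psi|=1$, and
\begin{equation}\label{flowbox}
\partial_t\Psi=X_H\circ\Psi,\qquad\partial_e\Psi=Z\circ\Psi+u\,X_H\circ\Psi
\end{equation}
for a function $u$ with $u(0,e)=0$. In the coordinates $(t,e)$ we have $Z=\partial_e-u\,\partial_t$. Computing its divergence, and differentiating the identity $\Psi(T(e),e)=\gamma(e)$, we get
\begin{equation}\label{u_formula}
u(t,e)=-\int_0^t(\dv Z)(\Psi(s,e))\,\dd s,\qquad T'(e)=-u(T(e),e).
\end{equation}
Thus $|T'|\leq CE^{-10}T$, so $T/T(E)$ stays between $1/2$ and $2$ on our interval. The area bound now gives $T(E)\leq E^{-11}$.

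By induction on the order of the derivatives,~\eqref{flowbox} and~\eqref{u_formula} show that $\Psi$ and $u$ are tame for $|t|\leq4E^{-11}$, and then that $T$ is tame. Since $|\det D\Psi|=1$ and $T\geq1$, the local inverses of $\Psi$ and the function $1/T$ are tame too. Take $\theta=t/T(e)$.
\end{proof}

We use Moser's twist theorem~\cite{Moser} in the following form. There is an integer $r$ with this property. Let $\theta_0\in\R/\Z$, and consider a map on $\R/\Z\times[-1,1]$ which is sufficiently $C^r$-close to $(\theta,y)\mapsto(\theta+\theta_0+y,y)$, and for which every essential Jordan curve meets its image. Then the map has an invariant essential Jordan curve on which it is conjugate to an irrational rotation.

Write $\varpi=1/T$ and $R=\Phi_H^1$. By Lemmas~\ref{lemma_twist} and~\ref{lemma_tame}, $|\varpi'(E)|\geq E^{22}$. Substitute $e=E+\lambda y$, where $\lambda=\pm E^a$ has the sign of $\varpi'(E)$, and put
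\[
q=\bigl\lceil1/(\lambda\varpi'(E))\bigr\rceil\leq2E^{-a-22}.
\]
Since $\varpi$ is tame, we can fix $a>11$, independently of $\nu$, so that $\lambda\varpi'(E)\to0$ and $q\lambda^j\varpi^{(j)}\to0$ uniformly for $2\leq j\leq r+1$. On $|y|\leq3$, the derivatives of order at most $r+1$ of the maps $R^i$, $|i|\leq q$, are then uniformly bounded, and
\[
R^q(\theta,y)=\bigl(\theta+q\varpi(E)+y+o(1),\,y\bigr)\qquad\text{in }C^r.
\]
By Lemmas~\ref{lemma_nf} and~\ref{lemma_tame}, on $|y|\leq2$ we have $R^{-1}\circ F={\rm id}+O(E^{\nu-b})$ in $C^r$, with $b$ independent of $\nu$. Fix $\nu>a+b+r+22$. The map $R^{-q}\circ F^q$ is the composition of the $q$ maps $R^{-i}\circ(R^{-1}\circ F)\circ R^i$, $0\leq i<q$, and each of them is ${\rm id}+O(E^{\nu-b})$ in $C^r$. Hence, on $|y|\leq1$,
\[
R^{-q}\circ F^q={\rm id}+O(qE^{\nu-b})={\rm id}+o(1)\qquad\text{in }C^r.
\]
Pass to a subsequence along which $q\varpi(E)$ converges in $\R/\Z$. Since $F$ preserves area and fixes $0$, every Jordan curve around $0$ meets its images under $F$ and $F^q$. So for small $E$, Moser's theorem gives a Jordan curve $\Gamma\subset\{H\leq2E\}$ around $0$ which is a minimal set of $F^q$.

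The curve $F(\Gamma)$ is also a minimal set of $F^q$, and it meets $\Gamma$. Hence $F(\Gamma)=\Gamma$. The disks bounded by these curves are invariant, and they shrink to $0$ as $E\to0$. \qed

\end{document}
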